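\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathsf e}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\Tk}{T_{\mathrm{kin}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\hD}{\widehat D}

\begin{document}
\title[Propagation of chaos beyond $\alpha=L^{-1}$]{Propagation of chaos in wave kinetic theory beyond the scaling law $\alpha=L^{-1}$}
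\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the wave kinetic equation, with propagation of chaos and of Gaussianity, for the cubic Schr\"odinger equation on almost every flat torus in dimension $d\geq3$. The result holds for all scaling laws $\alpha=L^{-\gamma}$ with $1<\gamma<d/2$, throughout the lifespan of the kinetic solution. Earlier derivations at the kinetic timescale required $\gamma\leq1$. The proof uses no high order diagram expansion. We show instead that the linearized flow has norm at most $L^\varepsilon$, and integrate by parts a bounded number of times in the Gaussian data. Rectangular tori are not covered.
\end{abstract}
\maketitle

\section{Introduction}

Wave kinetic theory predicts that the Fourier modes of a weakly nonlinear wave on a large torus remain asymptotically independent and Gaussian, with variances governed by a kinetic equation. The prediction concerns a joint limit in the size $L$ of the torus and the strength $\alpha=L^{-\gamma}$ of the nonlinearity. Deng and Hani proved it for $\gamma=1$ and short kinetic times in \cite{DH1,DH2}. They later treated all $0<\gamma\leq 1$, on the whole lifespan of the kinetic equation \cite{DH3,DH4}.

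They also observed that on generic tori the theory should be meaningful up to $\gamma=d/2$. When $\gamma>1$ the kinetic time is much longer than $L^2$, and the arithmetic of the torus decides which interactions are resonant. To our knowledge the kinetic timescale has not been reached for any $\gamma>1$ on any torus. Here we reach it for all $1<\gamma<d/2$ on almost every flat torus.

\subsection{The kinetic setup}
Let $d\geq3$ and let $Q$ be a positive definite symmetric $d\times d$ matrix. Write $Q(x,y)=Qx\cdot y$, $Q(x)=Q(x,x)$ and $\Delta_Q=(2\pi)^{-1}\sum Q_{ij}\partial_i\partial_j$. After a linear change of variables, the cubic Schr\"odinger equation on a flat torus of size $L$ reads
\begin{equation}\label{nls}\tag{NLS}
(i\partial_t-\Delta_Q)u+\alpha|u|^2u=0,\qquad x\in(\R/L\Z)^d.
\end{equation}
Rectangular tori correspond to diagonal $Q$. With $\Z_L^d=(L^{-1}\Z)^d$, we take
\begin{equation}\label{dat}\tag{DAT}
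u(t,x)=L^{-d/2}\sum_{k\in\Z_L^d}\widehat u(t,k)e^{2\pi ik\cdot x},\qquad \widehat u(0,k)=\sqrt{n_\ini(k)}\,g_k,
\end{equation}
where $n_\ini\geq0$ is Schwartz and the $g_k$ are independent standard complex Gaussians. The kinetic time is $\Tk=1/(2\alpha^2)$. The wave kinetic equation is
\begin{equation}\label{wke}\tag{WKE}
\partial_\tau n=\Kc(n),\qquad n(0)=n_\ini,
\end{equation}
\[
\Kc(n)(k)=\int\big\{n_1n_2n_3-nn_2n_3+n_1nn_3-n_1n_2n\big\}\,\boldsymbol\delta(\Omega)\,dk_1dk_3.
\]
Here $k_2=k_1+k_3-k$, $n=n(k)$, $n_j=n(k_j)$ and $\Omega=Q(k_1)-Q(k_2)+Q(k_3)-Q(k)$. Expectations involving $u$ are restricted to the event that a smooth solution exists on the time interval considered.

\subsection{Propagation of chaos for $1<\gamma<d/2$}
\begin{thm}\label{main}
There is a Lebesgue null set $\mathfrak Z$ of positive definite matrices with the following property. Let $Q\notin\mathfrak Z$, $1<\gamma<d/2$ and $\alpha=L^{-\gamma}$. Suppose that \eqref{wke} has a solution $n\in C([0,\tau_*];\mathcal S(\R^d))$, where $\tau_*>0$ is arbitrary, and put $T=\tau_*\Tk$.

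Then, for every $A$ and all large $L$, the problem \eqref{nls}--\eqref{dat} has a smooth solution on $[0,T]$ with probability at least $1-L^{-A}$. Moreover there is $\nu=\nu(d,\gamma)>0$ such that, for fixed $r\geq1$ and fixed integers $p_j,q_j\geq0$,
\begin{equation}\label{chaos}
\bigg|\E\prod_{j=1}^r\widehat u(t,k_j)^{p_j}\,\overline{\widehat u(t,k_j)}^{\,q_j}-\prod_{j=1}^r\mathbf 1_{p_j=q_j}\,p_j!\,n\Big(\frac t{\Tk},k_j\Big)^{p_j}\bigg|\lesssim L^{-\nu},
\end{equation}
uniformly in $t\in[0,T]$ and in distinct $k_1,\dots,k_r\in\Z_L^d$.
\end{thm}

The case $r=p_1=q_1=1$ is the derivation of \eqref{wke}. The general case is the conclusion of \cite[Theorem 1.3]{DH2}. The proof also shows that a single realization follows the mean spectrum, up to fluctuations on the central limit scale.

\begin{thm}\label{conc}
In the setting of Theorem \ref{main}, let $\phi$ be a bounded function on $\R^d$ and let $\varepsilon,A>0$. For large $L$, with probability at least $1-L^{-A}$,
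\[
\sup_{0\le t\le T}\Big|L^{-d}\sum_k\phi(k)\big(|\widehat u(t,k)|^2-\E|\widehat u(t,k)|^2\big)\Big|\leq L^{-d/2+\varepsilon}.
\]
\end{thm}

\begin{rem}\label{limits}
One would also like Theorem \ref{main} for generic \emph{diagonal} $Q$, which is the setting of \cite{DH1,DH2}. We have not proved this, and we do not know whether it is true. For diagonal $Q$ and $h$ on a coordinate axis, $Q(h,\cdot)$ is constant on about $L^{d-1}$ lattice points of the unit ball, so Lemma \ref{generic}(2) fails. Our theorem therefore does not contain those of Deng and Hani. We treat only Gaussian data. We also do not claim that the threshold $d/2$, which comes from counting exact resonances on rectangular tori, is sharp for nonrectangular ones.
\end{rem}

\subsection{Background literature}
Rigorous work on the kinetic limit of \eqref{nls} includes \cite{LS} at equilibrium and \cite{BGHS} out of equilibrium. We refer to \cite{DH4} for the history. The closest result in our regime is due to Collot and Germain \cite{CG}. For almost every $Q$ near the identity, they construct the solution and control its iterates up to time $L^{-\varepsilon}\min(\Tk,L^d)$. They leave the derivation of the kinetic equation open. Their proof rests on counting estimates of the same three kinds as \eqref{count3}--\eqref{count2} below, obtained by averaging over $Q$ and by the geometry of numbers. We use the same tools.

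Our tensor norms, and the rule for composing them, come from the random tensor theory of Deng, Nahmod and Yue \cite{DNY}. Black, Drogin and Hern\'andez \cite{BDH1,BDH2} replaced diagram expansions by the noncommutative Khintchine inequality and Gaussian concentration in the linear Anderson model. Deducing Gaussianity from a small second derivative is Chatterjee's second order Poincar\'e method \cite{Ch}. We use no estimate from \cite{CG,DH1,DH2,DH3,DH4}.

\subsection{Idea of the proof}
The solution is a function of the Gaussian vector $g$, and its derivative is the linearized flow $U$. As long as $\|U\|\leq L^\varepsilon$, concentration controls multilinear expressions in the solution almost as well as if it were Gaussian. We regard the nonlinearity, integrated over a kinetic time, as a tensor with four legs, called a vertex. From one leg to the other three it has norm about $1$. From two legs to the other two it has \emph{small} norm. This is where $\gamma>1$ is needed.

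The main step is to show that a vertex at a time later than $t$ is nearly orthogonal to observables of the solution at time $t$. Two integrations by parts join it by two lines to a vertex at an earlier time. The random matrices on these lines can be replaced by their means. By Galilean invariance these means are regular in $k$, and so the two lines disperse.

It then suffices to expand to second order on time steps of length $L^\eta$, with $\eta$ small. For $|\widehat u(k)|^2$ this yields \eqref{wke}. For $\tr(UU^*)^p$ it yields a linear Gronwall inequality whose coefficient is controlled by the solution of \eqref{wke}. Taking $p$ large recovers the bound on $U$, and Gaussian isoperimetry closes the bootstrap.

\subsection{Organization of the paper}
Section \ref{prelim} reduces both theorems to Proposition \ref{key}. Section \ref{counting} contains the deterministic estimates, and Section \ref{flow} sets up the bootstrap. Section \ref{arrow} proves the orthogonality just described. Section \ref{closing} completes the proof.

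\section{Preliminary reductions}\label{prelim}

\subsection{Parameters and notations}
Put $N=L^d$ and $\ee(x)=e^{2\pi ix}$. The large constants $C$ and small constants $c$ depend only on $(d,\gamma)$, and may change from line to line. Implicit constants in $\lesssim$, and the exponent in $L^{O(1)}$, may depend on everything except $L$. We choose $\eta\gg\theta\gg\kappa>0$ in this order, each small in terms of $(d,\gamma)$ and its predecessors. We then choose a large even integer $p$ and a large number $\ell$. Set
\[
\Delta=L^\eta,\qquad R=L^\kappa,\qquad K=L^{d/p}\leq R^{1/8}.
\]
Quantities that are $O(L^{-A})$ for every $A$ are \emph{negligible}, and are omitted. An event has \emph{high probability} if its complement has negligible probability. We write $X\prec Y$ if $|X|\leq R^CY$ with high probability. Note that $C$ does not depend on $\kappa,p,\ell$. After the cutoff introduced below, all our random variables have size $L^{O(1)}$ and are $L^{O(1)}$-Lipschitz in their parameters. Such bounds therefore pass to moments, and hold for all values of the parameters simultaneously.

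Let $\Lambda$ be the set of indices $\mu=(k,\zeta)$ with $k\in\Z_L^d$, $|k|\leq3R$ and $\zeta=\pm$. The \emph{conjugate} index is $\bar\mu=(k,-\zeta)$. A sequence $b_k$ is identified with the vector having $b_{(k,+)}=b_k$ and $b_{(k,-)}=\overline{b_k}$, so real-linear maps become matrices. The legs of a tensor range over $\Lambda$. A contraction pairs $\mu$ with $\bar\mu$, and $X(w)$ denotes $X$ contracted with $w$ along one leg.

For a splitting of the legs into inputs $I$ and outputs $O$, let $\|X\|_{I|O}$ be the operator norm. Let $\|X\|_{a|b}$ be its maximum over splittings with $|I|=a$ and $|O|=b$. We write $\|X\|_2$ for the Hilbert--Schmidt norm, $\|X\|_q$ for Schatten norms, and $\|X\|_\inj$ for the supremum of $|X(v_1,v_2,\dots)|$ over unit vectors. We use three standard facts.

\smallskip
\noindent\textbf{(N)} Order the tensors in a network, and direct each bond from the earlier tensor to the later one. The network is then a composition of operators. Its norm is at most the product of the norms of its tensors, each taken from its incoming to its outgoing legs. We say that a tensor is $(a|b)$ if it has $a$ incoming and $b$ outgoing legs.

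\smallskip
\noindent\textbf{(G1)} Let $D$ be the gradient in $g$, which adds one leg. Let $g'$ be an independent copy of $g$, and let $\hD X=(DX)(\vartheta g+\sqrt{1-\vartheta^2}g')$. Then
\[
\operatorname{Cov}(X,Y)=\int_0^1\E[\hD X\cdot DY]\,d\vartheta .
\]
We suppress the integral in $\vartheta$. When this identity is iterated, it is applied to the enlarged Gaussian vector $(g,g')$. Derivative legs then range over several copies of $\Lambda$, which affects nothing.

\smallskip
\noindent\textbf{(G2)} For a matrix $X(g)$ of dimension $L^{O(1)}$ and fixed $q<\infty$,
\[
\big\|\|X-\E X\|_{I|O}\big\|_{L^q}\lesssim\sqrt{\log L}\,\big\|\|DX\|_{I\mu|O}+\|DX\|_{I|O\mu}\big\|_{L^q},
\]
where $\mu$ is the derivative leg. This follows from Pisier's inequality $\E F(X-\E X)\leq\E F(\frac\pi2DX\cdot g')$ for convex $F$ \cite{Pi}, and the noncommutative Khintchine inequality \cite{LP}. See also \cite{HT}.

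\subsection{Reduction of \eqref{nls}}
Let $\mathfrak m=N^{-1}\|u\|_{L^2}^2$, which is conserved. Writing $\widehat u(t,k)=e^{2i\alpha\mathfrak mt}\ee(tQ(k))a_k(t)$ gives
\begin{equation}\label{eqa}
\partial_ta_k=\frac{i\alpha}N\sum_{k_1-k_2+k_3=k}\epsilon\,\ee(t\Omega)\,a_{k_1}\overline{a_{k_2}}a_{k_3}.
\end{equation}
Here $\epsilon=1$ if $k_2\notin\{k_1,k_3\}$, $\epsilon=-1$ if $k_1=k_2=k_3$, and $\epsilon=0$ otherwise.

Let $0\le\chi\le1$ be a smooth cutoff at scale $R$, equal to $1$ on $|k|\leq R$ and supported in $|k|\leq2R$. Multiply the summand in \eqref{eqa} by $\chi(k)\chi(k_1)\chi(k_2)\chi(k_3)$, and the data by $\chi(k)$. From now on $a$ is the solution of this truncated system, which is Hamiltonian and conserves mass. Put
\[
b_k=\jb k^\ell a_k,\qquad n^\ell(t,k)=\jb k^{2\ell}n(t/\Tk,k).
\]
Then $b(0)=\mathsf ag$, where the multiplier $\mathsf a=\chi\jb k^\ell\sqrt{n_\ini}$ is bounded and Lipschitz.

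\begin{df}
A \emph{vertex} is a family of $4$-tensors
\[
V_t(\mu_1,\dots,\mu_4)=\frac\alpha N\,\epsilon\,W\,\ee(-t\Omega),\qquad \Omega=\sum_j\zeta_jQ(k_j),
\]
supported where the charge $\sum\zeta_j$ and the momentum $\sum\zeta_jk_j$ vanish. Here $\epsilon=1$ if no two indices are conjugate, $\epsilon=-1$ if all $k_j$ coincide, and $\epsilon=0$ otherwise. For each choice of signs, the symbol $W$ is a smooth function supported in $|k_j|\leq2R+2$, with derivatives up to order $C$ bounded by $O(1)$. For an interval $J\subset[0,2T]$, we write $V_J^\lambda=\int_J\ee(\lambda t)V_t\,dt$.
\end{df}

Since $\jb k\lesssim\jb{k_1}\jb{k_2}\jb{k_3}$, we have $\partial_tb=V_t(b,b,b)$ for a vertex $V$ that is symmetric in its last three legs. The linearized flow solves $\partial_tU=3V_t(b,b)U$ with $U(0)=1$, and
\begin{equation}\label{DU}
Db=U\mathsf a,\qquad DU(t)=6\,U(t)\int_0^tU(s)^{-1}V_s\big(b(s),Db(s)\big)U(s)\,ds.
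\end{equation}

We use two symmetries. First, the substitution $g_k\mapsto\ee(x_0+x\cdot k)g_k$ multiplies each leg of $b$, $U$, $DU,\dots$ by the corresponding phase. We call such tensors \emph{covariant}. The mean of a covariant tensor conserves charge and momentum. In particular, covariant vectors have mean zero and covariant matrices have diagonal mean.

Second, $\Omega$ is unchanged when all $k_j$ are translated by the same $h\in\R^d$. Let $X^h$ denote the object $X$ constructed with $\mathsf a$ and all symbols translated by $h$. If $h\in\Z_L^d$, the objects $X^h$ jointly have the law of the objects $X$ with all indices translated by $h$. Our estimates are uniform in $h$, and we write them for $h=0$.

\subsection{Reduction of Theorems \ref{main} and \ref{conc}}
\begin{prop}\label{key}
There is a smooth invariant function $\Theta(g)\in[0,1]$, equal to $1$ with high probability, with the following properties. On its support $g,\Theta,b$ and their derivatives have size $L^{O(1)}$, and for $0\le t\leq T$,
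\[
\|U(t)^{\pm1}\|\lesssim K,\qquad\|D^2b(t)\|_\inj\leq L^{-c}.
\]
Moreover $\big|\E|b_k(t)|^2-n^\ell(t,k)\big|\leq L^{-c\eta}$, uniformly in $t\leq T$ and $k$.
\end{prop}

Whenever we apply (G1) or (G2), all random objects are understood to be multiplied by $\Theta$. This changes identities only by terms of polynomial size on an event of negligible probability.

\begin{proof}[Proof of Theorems \ref{main} and \ref{conc}]
\emph{Step 1: the truncated system.} Let $\Gamma_{\mu\mu'}=\hD b_\mu\cdot Db_{\mu'}$, integrated over $\vartheta$. Its mean is $\E b_\mu b_{\mu'}$, and its gradient is $\prec L^{-c}$. By (G2), $\Gamma_{\mu\mu'}-\E b_\mu b_{\mu'}\prec L^{-c}$. By (G1),
\[
\E\prod_jb_{\mu_j}=\sum_{j\geq2}\E\Big[\Gamma_{\mu_1\mu_j}\prod_{i\neq1,j}b_{\mu_i}\Big].
\]
By induction all moments are $O(1)$, and they obey Wick's formula up to $O(L^{-c})$. This proves \eqref{chaos} for $a$.

The gradient of $N^{-1}\sum\phi|a_k|^2$ is $O(KN^{-1/2})$ with high probability, by conservation of mass. So (G2), with $p$ large, proves Theorem \ref{conc} for $a$.

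\emph{Step 2: an approximate solution.} Fix $A$. We will show that, with high probability, the solution of the full equation \eqref{eqa} exists and stays within $L^{-A}$ of $a$ in $H^d$, provided $\ell$ is large. This suffices. Indeed, on the exceptional event $|\widehat u|\le\|u(0)\|_{L^2}$. The random phase $e^{2i\alpha\mathfrak mt}$ cancels in \eqref{chaos} if $\sum p_j=\sum q_j$, and otherwise the moment vanishes by gauge invariance.

Let $a^\flat$ be $a$ cut off smoothly to $|k|\leq2R^{1/4}$, and let $u^\flat$ be the function with Fourier coefficients $\ee(tQ(k))a_k^\flat$. By (G2), $|b_k|\leq K^2$ and $\|u^\flat\|_{L^\infty}\leq K^2$ with high probability. Hence $a-a^\flat$, the error with which $a^\flat$ solves \eqref{eqa}, and the error in the data are all $O(L^CR^{-\ell/4})$ in $H^d$.

Let $\partial_tv=\mathcal A_tv+f$ be the linearization of \eqref{eqa} at $a^\flat$, with a source $f$. We claim that, in $\ell^2$ norms,
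\begin{equation}\label{lin}
\sup_{t\le T}\|v\|\leq L^C\mathcal S,\qquad \mathcal S=\|v(0)\|+\sup_{t\le T}\|f\|.
\end{equation}
A spatial derivative of $v$ solves the same equation, with a source controlled by lower derivatives. So \eqref{lin} implies the same bound in $H^d$. The nonlinear remainder is at most $L^C(\|v\|_{H^d}^2+\|v\|_{H^d}^3)$, and a continuity argument then finishes the proof.

\emph{Step 3: proof of \eqref{lin}.} The linearized flow of the truncated system, between any two times, has norm $O(K^2)$ on $\ell^2$ with weight $\jb k^\ell$. It is symplectic, so the same holds with weight $\jb k^{-\ell}$, and by interpolation with no weight. Its generator differs from $\mathcal A_t$ by an operator of norm $L^C$ with range in $\{|k|\geq R/2\}$, up to $O(L^CR^{-\ell/4})$. Let $v_{\rm lo}$ be the part of $v$ with $|k|\leq2R^{1/2}$. Duhamel's formula gives
\begin{equation}\label{low}
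\|v_{\rm lo}\|\leq L^C\mathcal S+L^CR^{-\ell/4}\sup\|v\|.
\end{equation}

In $\partial_t\|v\|^2$ the real potential $2|u^\flat|^2-2\mathfrak m$ does not contribute, and the variation of $\mathfrak m$ involves only $v_{\rm lo}$. To remove the high frequency part of the term $(u^\flat)^2\bar v$, put
\[
Z=\frac\alpha N\sum_{k_1+k_3=k_2+k_4,\ |k_2|>R^{1/2}}\frac{\ee(t\Omega)}\Omega\,a^\flat_{k_1}\overline{v_{k_2}}\,a^\flat_{k_3}\overline{v_{k_4}}.
\]
Here $|\Omega|\gtrsim R$. Expand $1/\Omega$ in a Fourier series in $(k_1,k_3)$, on a box of size $CR^{1/4}$. The coefficients depend on $k_2$, and their suprema have sum $O(1/R)$. Thus this quadrilinear form is bounded on $L^\infty\times L^2\times L^\infty\times L^2$ with norm $O(\alpha/R)$. It follows that $|Z|\lesssim\alpha K^4R^{-1}\|v\|^2$, and that
\[
\partial_t\big(\|v\|^2-\pi^{-1}\operatorname{Re}Z\big)\lesssim\alpha^2K^8R^{-1}\|v\|^2+L^C\|v_{\rm lo}\|^2+\|f\|\|v\|.
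\]
Since $\alpha^2TK^8/R\lesssim1$, Gronwall's inequality and \eqref{low} prove \eqref{lin}.
\end{proof}

The rest of the paper proves Proposition \ref{key}.

\section{Counting and dispersive estimates}\label{counting}
In this section all wave numbers lie in $\Z_L^d$ and have size at most $CR$. Also $0\leq\sigma\leq L$. Let $\Pi(z)=\sum_{q\in\Z^d}\jb{z-Lq/2}^{-2d}$.

\begin{lem}\label{generic}
There is a null set $\mathfrak Z$ such that the following hold for $Q\notin\mathfrak Z$.
\begin{enumerate}
\item $\displaystyle\mathcal E(\sigma):=\int_{\sigma\leq|t|\leq CT}N^{-1}\sum_h\Pi(tQh)\,dt\prec\jb\sigma^{-c}$.
\item For $h\neq0$ and $\omega\in\R$, we have $\#\{k:|Q(h,k)-\omega|\leq1/T\}\prec\alpha NL^{-c}$.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to take $Q$ uniformly distributed in a small ball of positive definite matrices. For $h\neq0$, the vector $Qh/|h|$ then has a bounded density on a bounded set.

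(1) The mean of $\Pi(tQh)$ is $O(\jb{t|h|}^{-d}+N^{-1})$. So the mean of $\mathcal E(\sigma)$ is $\prec\jb\sigma^{1-d}+T/N$, including the term $h=0$. Note that $T/N\sim L^{2\gamma-d}$ is a negative power of $L$. With $m=Lh$ and $s=t/L^2$,
\[
\Pi(tQh)=\sum_q\jb{L(sQm-q/2)}^{-2d},
\]
which changes by a bounded factor when $L$ is doubled. We may therefore round $L$, and the ranges of $m$ and $s$, to powers of $2$. By Markov's inequality and Borel--Cantelli, for almost every $Q$ we lose at most $L^\varepsilon$ over the mean, for every $\varepsilon>0$.

(2) There are $O(H^d)$ primitive sublattices $\mathcal L\subset\Z^d$ of rank $s$ and determinant at most $H$ \cite{Sc}. By Borel--Cantelli, for almost every $Q$ and every $\varepsilon>0$, the orthogonal projection onto the span of $\mathcal L$ satisfies
\[
|\pi_{\mathcal L}Qm|\gtrsim|m|\,(|m|\det\mathcal L)^{-d/s-\varepsilon}\qquad(0\neq m\in\Z^d,\ 1\leq s<d).
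\]
Let $m=Lh$. Taking differences, it suffices to count the integer points of the convex set
\[
\{y:|y|\leq CRL,\ |Qm\cdot y|\leq2L^2/T\}.
\]
Suppose they span a subspace of dimension $s\ge1$, whose integer points form $\mathcal L$. By Blichfeldt's theorem \cite{Bl}, their number is $O(\mathrm{vol}_s/\det\mathcal L)$, where $\mathrm{vol}_s$ is the volume of the section by this subspace. If $s=d$ this is $\prec L^{d+1}/T$. If $s<d$, we use $\min(x,y)\leq x^{1-s/d}y^{s/d}$ and $\det\mathcal L\le (CRL)^d$ to bound it by
\[
\prec\frac{L^{s-1}}{\det\mathcal L}\min\Big(L,\frac{L^2(|m|\det\mathcal L)^{d/s}}{T|m|}\Big)\prec L^{s+1}T^{-s/d}\lesssim L^dT^{1/d-1}.
\]
The last bound also covers $s=0$. After division by $\alpha N$, the two bounds become $L^{1-\gamma}$ and $T^{1/d-1/2}$. Both are negative powers of $L$.
\end{proof}

\begin{lem}\label{disp}
Fix $h_0$ and signs $\zeta_1,\zeta_2,\zeta_3$ that are not all equal. Let
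\[
G(t,k_3)=N^{-1}\sum_{k_1,k_2:\ \sum\zeta_jk_j=h_0}\varphi(k_1,k_3)\,\ee\Big(t\sum_{j=1}^3\zeta_jQ(k_j)\Big),
\]
where $\varphi(\cdot,k_3)$ is supported in $|k_1|\leq CR$, with derivatives up to order $C$ bounded by $1$. If $|f|\leq1$ and $f$ is supported in $\sigma\leq|t|\leq CT$, then
\[
N^{-1}\sum_{k_3}\Big|\int f(t)G(t,k_3)\,dt\Big|\prec\jb\sigma^{-c}.
\]
\end{lem}
\begin{proof}
If $\zeta_1=-\zeta_2$, the phase is linear in $k_1$. Poisson summation gives $G\prec\Pi(tQh)$, where $h=k_1-k_2$ is an injective function of $k_3$. Now apply Lemma \ref{generic}(1).

Otherwise we may take the signs to be $(+,+,-)$. With $y=k_1-k_2$, the energy is
\[
\tfrac12Q(y)-\tfrac12Q(k_3-h_0)+Q(h_0).
\]
Fix the class of $k_3$, and hence of $y$, modulo $2\Z_L^d$. Expand $\varphi$ in a Fourier series in $y$. It then suffices to bound $\int|fG_1G_2|\,dt$, where
\[
G_1=N^{-1}\sum_y\varphi_0(y/R)\,\ee\big(x\cdot y+tQ(y)/2\big),\qquad G_2=N^{-1}\sum_{k_3}\varepsilon(k_3)\,\ee\big(-tQ(k_3-h_0)/2\big).
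\]
Here $\varphi_0$ is a fixed bump function, $x\in\R^d$ and $|\varepsilon|\leq1$. Weyl differencing and Poisson summation give $|G_1|^2\prec N^{-1}\sum_h\Pi(tQh)$. Hence
\begin{equation}\label{weyl}
\int_{\sigma\leq|t|\leq CT}|G_1|^2\,dt\prec\jb\sigma^{-c}.
\end{equation}
Next, integrate $|G_2|^2$ against a Fej\'er weight at scale $T$. This weight has a nonnegative Fourier transform, so the integral increases when $\varepsilon$ is replaced by a smooth nonnegative majorant. By \eqref{weyl} it is $\prec1$. The Cauchy--Schwarz inequality concludes.
\end{proof}

Fix the signs and the momentum of a pair or triple of indices, and confine its energy $\sum\zeta_jQ(k_j)$ to an interval of length $1/T$. Then
\begin{align}
\#\{\text{triples}\}&\prec N^2/T&&\text{if the signs are not all equal},\label{count3}\\
\#\{\text{pairs}\}&\prec\alpha NL^{-c}&&\text{if the signs are equal, or the momentum is nonzero}.\label{count2}
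\end{align}
To see this, majorize the interval by a function whose Fourier transform is supported in $|t|\leq CT$. Then \eqref{count3} follows from Lemma \ref{disp} with $\sigma=0$. For equal signs, the number of pairs is
\[
\lesssim NT^{-1}\int_{|t|\le CT}|G_1|\,dt\prec NT^{-1}\big(\sigma+T^{1/2}\sigma^{-c}\big),
\]
and we take $\sigma=L^{1/2}$. For opposite signs, \eqref{count2} is Lemma \ref{generic}(2).

\begin{lem}\label{vertex}
There is $c_0=c_0(d,\gamma)>0$ such that every vertex satisfies
\[
\|V_J^\lambda\|_{1|3}\prec(|J|/T)^{1/2},\qquad\|V_J^\lambda\|_{2|2}\prec L^{-c_0},\qquad\|V_t\|_{1|3}+\|V_t\|_{2|2}\prec\alpha.
\]
The first two bounds hold for any tensor with the support of a vertex whose entries are $O(\alpha N^{-1}\min(|J|,|\Omega-\lambda|^{-1}))$.
\end{lem}
\begin{proof}
By conservation of momentum, the slices obtained by fixing one index have disjoint supports. So the $1|3$ norm is the largest $\ell^2$ norm of a slice, and \eqref{count3} applies. For the $2|2$ norm, use Schur's test and \eqref{count2}. A row indexed by a conjugate pair has $O(1)$ nonzero entries, each of size $O(\alpha T/N)$. The bounds for $V_t$ follow in the same way from trivial counts.
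\end{proof}

The next lemma says that $V_J^\lambda(f)$ is spread evenly over each of its legs, whatever $f$ is.

\begin{lem}\label{flat}
Let $f$ be a unit vector, possibly with additional legs. Let $B$ be contracted with $V_J^\lambda(f)$ along one or two of the three remaining legs of the vertex. Suppose that $B$ has norm at most $1$ from the contracted legs to its other legs, and that $\|B\|_2\leq\beta N^{1/2}$. Then
\[
\|V_J^\lambda(f)\cdot B\|_2\prec\beta^c+L^{-c}.
\]
\end{lem}
\begin{proof}
We may assume $\beta\le1$. Summing squares, we may assume that $f$ has one leg. Fix all signs. Expanding $W$ in a Fourier series, we reduce to $W=1$ on $\Lambda^4$. Replacing $\epsilon$ by $1$ changes $V_J^\lambda(f)$ by $\prec(T/N)^{1/2}$ in Hilbert--Schmidt norm, so we do this too.

Number the remaining legs so that $B$ is attached to leg $3$ or to legs $1,2$. Define a matrix $\Phi\ge0$ on leg $3$ by $\langle v,\Phi v\rangle=\|V_J^\lambda(f,v)\|_2^2$. In both cases the polar decomposition gives $\|V_J^\lambda(f)\cdot B\|_2^2=\tr(\Phi Y)$, with $0\leq Y\leq1$ and $\tr Y\leq\beta^2N$.

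Let $f(t,x)$ and $v(t,x)$ be the free Schr\"odinger waves, or their conjugates, with Fourier coefficients $f$ and $v$. Absorb $\mathbf 1_J\ee(\lambda t)$ into $f(t,x)$. With the unitary space-time Fourier transform, Plancherel's theorem gives
\[
\langle v,\Phi v\rangle\leq\alpha^2\sum_{|h|\le CR}\int|\widehat{fv}(\omega,h)|^2\,|\mathsf m(\omega,h)|\,d\omega.
\]
Here $\mathsf m(\cdot,h)$ is the Fourier transform in $t$ of
\[
\mathbf 1_{|t|\leq2T}\,N^{-1}\sum_{\zeta_1k_1+\zeta_2k_2=h}\varphi_0(k_1/R)\,\ee\big(t\zeta_1Q(k_1)+t\zeta_2Q(k_2)\big).
\]
Let $\sigma=\min(\beta^{-1/3},L)$. Split $\mathsf m=\mathsf m'+\mathsf m''$ according as $|t|\leq\sigma$ or not, so that $\mathsf m'\prec\sigma$. Split $f=f'+f''$ according as $|f(t,x)|\leq\sigma N^{-1/2}$ or not.

The Strichartz estimate of Bourgain and Demeter holds on every flat torus \cite[Theorem 2.4 and the remark after it]{BD}. After rescaling, and because $T\geq L^2$, it reads
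\[
\iint|f|^{2+4/d}\,dx\,dt\prec TN^{-2/d}.
\]
Hence $\|f''\|_{L^2_{t,x}}^2\prec T\sigma^{-4/d}$.

The quadratic form associated with $(f',\mathsf m')$ has norm $\prec\sigma^3/N$. When $v$ is the basis vector with wave number $k_3$, the function $\widehat{fv}$ is a translate of $N^{-1/2}\widehat f$ by $\zeta_3(Q(k_3),k_3)$. So Lemma \ref{disp} bounds the traces of the forms associated with $(f',\mathsf m'')$ and $(f'',\mathsf m)$. They are $\prec\sigma^{-c}$ and $\prec\sigma^{-4/d}$ respectively. Altogether $\tr(\Phi Y)\prec\sigma^3\beta^2+\sigma^{-c}$.
\end{proof}

\section{The linearized flow}\label{flow}

\subsection{Freezing the time dependence}
For a function $F$ on an interval $J=[t_0,t_1]$, let
\[
\|F\|_{*J}=\sup_{\lambda\in\R,\ J'\subset J}\Big\|\int_{J'}\ee(\lambda t)F(t)\,dt\Big\|,
\]
where $J'$ runs over subintervals. In our applications only $|\lambda|\leq L^{O(1)}$ matters, by integration by parts. The cosine series of a function $X$ on $J$ is
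\[
X(t)=X_0+\sum_{m\geq1}\frac{X_m}m\cos\frac{\pi m(t-t_0)}{|J|},\qquad X_m=-\frac2\pi\int_J\partial_tX\,\sin\frac{\pi m(t-t_0)}{|J|}\,dt,
\]
where $X_0$ is the average of $X$. If $\partial_tX$ has size $L^{O(1)}$, Parseval's identity lets us discard all $m\geq L^{O(1)}$. So $X$ is a superposition, of total weight $O(\log L)$, of terms $\ee(\lambda t)X_m$. We call this \emph{freezing} $X$, and call the $X_m$ its \emph{components}. They depend linearly on $X$. In particular,
\begin{equation}\label{prod}
\|FX\|_{*J}\lesssim\|F\|_{*J}\big(\sup\|X\|+\log L\,\|\partial_tX\|_{*J}\big).
\end{equation}
Freezing $\int_0^t\ee(\lambda s)V_s\,ds$ shows that a time-ordered integral of two vertices is a superposition of products of tensors $V_J^\lambda$.

\subsection{The bootstrap}
Let $T'\leq T$. A \emph{block} is a subinterval of $[0,T']$ of length at most $R^{-C_1}T$. The constant $C_1=C_1(d,\gamma)$ is fixed in Lemma \ref{tame}. Let $c_1=c_0/4$, and let $\Gc(T',z)$ be the set of $g\in\mathbb C^\Lambda$ such that
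\begin{enumerate}
\item[(i)] $\|g\|\leq zN$, and $\|U(t)^{\pm1}\|\leq zK$ for $t\leq T'$;
\item[(ii)] $\|V(b,b)\|_{*J}\leq zR^{-1}$ for every block $J$, in operator norm;
\item[(iii)] $\|V(b)\|_{*[0,T']}\leq zL^{-c_1}$, in the norm $\|\cdot\|_\inj$.
\end{enumerate}

\begin{lem}\label{stab}
Let $1\le z\leq5$.
\begin{enumerate}
\item On $\Gc(T',z)$, for a block $J=[t_0,t_1]$, the matrix $\widetilde U=U(t)U(t_0)^{-1}$ satisfies $\|\partial_t\widetilde U^{\pm1}\|_{*J}\lesssim R^{-1}$. Also $\|\partial_tU^{\pm1}\|_{*[0,T']}\leq R^C$ and $\|DU\|_\inj\leq R^CL^{-c_1}$.
\item For $z\le4$, the $L^{c_1/2}$-neighborhood of $\Gc(T',z)$ lies in $\Gc(T',z+1)$. The set $\Gc(T',z)$ also lies in $\Gc^h(T'',z+1)$ if $|h|+|T''-T'|\leq L^{-C_2}$, for a suitable $C_2=O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
By (ii) and \eqref{prod}, the quantity $x=\|\partial_t\widetilde U^{\pm1}\|_{*J}$ satisfies $x\lesssim R^{-1}(1+x\log L)$. This is the first bound. Summing over blocks gives the second. The third follows from (iii) by freezing the three matrices under the integral in \eqref{DU}.

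For (2), differentiate in $g$ along a unit vector $v$, and freeze $D_vb=U\mathsf av$. The derivative of $V(b,b)$ is $2V(b,D_vb)$, which is at most $R^CL^{-c_1}$ in the norm of (ii), by (iii). The derivative of $V(b)$ is $V(D_vb)$, which is at most $R^CL^{-c_0}$ in the norm of (iii), by Lemma \ref{vertex}. With part (1), a continuity argument along a segment gives the first claim.

By conservation of mass and Duhamel's formula, the quantities in (i)--(iii) are $L^{O(1)}$-Lipschitz in $T'$ and $h$ as long as (i) holds. This gives the second claim.
\end{proof}

Suppose that, for some $T_0<T$,
\begin{equation}\label{hyp}
\mathbb P\big(\Gc^h(T_0,1)\big)\geq\tfrac12\quad\text{for every }h.
\end{equation}
This is true for $T_0=0$. Put $T'=\min(T,T_0+L^{-C_2})$. By Gaussian isoperimetry \cite{Le}, the $r$-neighborhood of a set of measure at least $1/2$ has measure at least $1-e^{-cr^2}$. By Lemma \ref{stab} and a net in $h$, the events $\Gc^h(T',4)$ therefore hold simultaneously, with high probability.

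Define $\Theta$ by mollifying, at unit scale, the indicator of the $\frac12L^{c_1/2}$-neighborhood of $\Gc(T_0,1)$. It equals $1$ with high probability and is supported in $\Gc(T',3)$. On its support, all $g$-derivatives of $\Theta$, $b$ and $U^{\pm1}$ have size $L^{O(1)}$, by \eqref{DU}.

From now on we work on $[0,T']$ under the hypothesis \eqref{hyp}. We will prove \eqref{hyp} with $T'$ in place of $T_0$, together with the last assertion of Proposition \ref{key} on $[0,T']$. No constant depends on $T_0$. Finitely many steps then prove Proposition \ref{key}.

\subsection{Tame tensors}
\begin{df}
A covariant tensor with at least two legs is \emph{tame} if it and its $g$-derivatives have norm $\prec1$ for every splitting into two nonempty sets of legs. A covariant vector $w$ is a \emph{field} if $Dw$ is tame. A \emph{dressing} is a tame matrix $M$ with $\|M^h-M\|_2\prec|h|N^{1/2}$ for $|h|\leq1$.
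\end{df}

The exponent of $R$ may depend on the order of the derivative; only an absolutely bounded number of derivatives is used. By (N), the contraction of two tame tensors along a single bond is tame, since the bond can be directed so that each tensor has an input and an output. Products of dressings are dressings. Tame tensors and fields have Hilbert--Schmidt norm $\prec N^{1/2}$. By (G2), the entries of a field are $\prec1$.

If $B=(B_\mu)$ is a tame $3$-tensor, viewed as a family of matrices, then
\begin{equation}\label{holder}
\sum_\mu\|XB_\mu Y\|_2^2\prec\|X\|_q^2\,\|Y\|_{q'}^2,\qquad\frac1q+\frac1{q'}=\frac12.
\end{equation}
This follows from (N) for $q=2,\infty$, and from interpolation otherwise.

\begin{lem}\label{contract}
Let $w,w',w''$ be fields.
\begin{enumerate}
\item Let $\mathsf V$ be a deterministic tensor with the support of a vertex, with $\|\mathsf V\|_{1|3},\|\mathsf V\|_{2|2}\leq1$. Then $\mathsf V(w)$ and $\mathsf V(w,w')$ are tame, and $\mathsf V(w,w',w'')$ is a field.
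\item $\|V_J^\lambda(w)\|_\inj\prec L^{-c_0/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The tensor $\mathsf V(w)$ has mean zero and tame derivative $\mathsf V\cdot Dw$, so it is tame by (G2). Then $\mathsf V(w,w')$ has a tame derivative. The covariance of $w,w'$ is diagonal, so the mean of $\mathsf V(w,w')$ involves only entries in which all $k_j$ coincide. It is therefore $\prec1$, and (G2) applies again. The last claim follows by differentiating.

(2) Write $V=V_J^\lambda$. Let $\Psi$ be the contraction of $V(w)$ with its conjugate along one leg. Its free legs are $i,j$ on the first factor and $i',j'$ on the second. For unit vectors $v,v'$,
\[
\|V(w,v,v')\|^2\leq\E\|V(w,v,v')\|^2+\|\Psi-\E\Psi\|_{ii'|jj'}.
\]
The first term is $\prec\|V(v,v')\|_2^2\prec L^{-2c_0}$. In $D\Psi$, one factor is a bare vertex. Whichever side the derivative leg is on, the bond can be directed so that this vertex is $(2|2)$. So the second term is $\prec L^{-c_0}$, by (G2).
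\end{proof}

\begin{lem}\label{tame}
The values and components of $b$ are fields, and those of $U^{\pm1}$ are dressings. The values and components of $b^h-b$ and $DU^h-DU$ have Hilbert--Schmidt norm $\prec|h|N^{1/2}$. Conditions (ii) and (iii) hold with $z=1$, with high probability.
\end{lem}
\begin{proof}
For the values and components of $U^{\pm1}$, the bounds in the definition of tameness hold at order zero, by Lemma \ref{stab}. Suppose they hold up to order $j$. The proof of Lemma \ref{contract} then gives them up to order $j$ for $V_J^\lambda(w)$ and $V_J^\lambda(w,w')$, where $w,w'$ are components of $b$. Freeze all factors in \eqref{DU}, and then in
\[
\partial_tDU=6V(b,Db)U+3V(b,b)DU.
\]
Every term is a tree of tensors joined by single bonds. This gives the bounds at order $j+1$ for $U$, and hence for $U^{-1}$.

The derivative $\partial_hV$ is a vertex, and
\begin{align*}
\partial_hb&=U\Big(\partial_h\mathsf a\,g+\int_0^tU^{-1}(\partial_hV)(b,b,b)\,ds\Big),\\
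\partial_hU&=U\int_0^tU^{-1}\big[3(\partial_hV)(b,b)+6V(b,\partial_hb)\big]U\,ds.
\end{align*}
After freezing, the first expression has norm $\prec N^{1/2}$. So does the second in Hilbert--Schmidt norm, because $V_J^\lambda(w)$ is tame. Differentiating \eqref{DU} in $h$ gives the same bound for $\partial_hDU$. The same argument applies to the components. Now integrate in $h$.

Condition (iii) follows from Lemma \ref{contract}(2). On a block, the components of $Db$ have norm $O(K)$. The proof of Lemma \ref{contract}(1) therefore gives
\[
\|V(b,b)\|_{*J}\leq R^C\big(R^{-C_1/2}+L^{-c_0}\big),
\]
with $C$ independent of $C_1$. Taking $C_1$ large proves (ii).
\end{proof}

It remains to improve (i). Put $S=UU^*$. By Lemma \ref{stab}(1), the components of $S^{\pm1}$ on a block $[t_0,t_1]$ have $q$-th Schatten norm $O(\|S(t_0)^{\pm1}\|_q)$, for every $q$.

\section{Double bonds and the arrow of time}\label{arrow}
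Throughout this section $0\leq\sigma\leq L$, and $\varrho$ denotes $\jb\sigma^{-c}$.

\subsection{Double bonds}
Let $V,V'$ be vertices, let $M_1,M_2$ be dressings, and let $J\subset[0,T']$. Define
\[
\Dc=\int_J\int_0^t\ee(\lambda t+\lambda's)\,V_{t+\sigma}\cdot(M_1\otimes M_2)\cdot V'_s\,ds\,dt.
\]
The two vertices are joined by two lines, which carry $M_1$ and $M_2$. The free legs are $i,j$ on $V$ and $i',j'$ on $V'$.

\begin{lem}\label{double}
Let $M_3$ be a dressing joining $j$ to $j'$, and let $w$ be a field inserted in $i'$. Then
\[
\textup{(a)}\ \ \|\Dc\|_{ii'|jj'}\prec\varrho,\qquad\textup{(b)}\ \ \|\Dc\cdot M_3\|_{i|i'}\prec\varrho,\qquad\textup{(c)}\ \ \|\Dc(w)\|_{i|jj'}\prec\varrho.
\]
\end{lem}
\begin{proof}
Except at the end of Step 3, we freeze the time ordering and treat $V,V'$ as tensors of the form $V_J^\lambda$.

\emph{Step 1: fluctuations in (a) and (b).} The derivative in $g$ places $B=DM_l$ on one line. If the derivative leg is an output, use the order $V,V',B$; then $V'$ is $(2|2)$ and $B$ is $(2|1)$. If it is an input, use the order $B,V,V'$; then $V$ is $(2|2)$. By (G2), both tensors are within $\prec L^{-c}$ of their means.

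\emph{Step 2: regularity of the means.} The tensor $\E\Dc$ conserves charge and momentum. So, for fixed $i,i'$, the indices $j$ and $j'$ determine each other. By Schur's test and symmetry, (a) reduces to a bound for
\[
r(i,i')=\sum_{j,j'}|\E\Dc(i,j,i',j')|.
\]
This is the maximum of $|\E\Dc(i,i')\cdot Y|$ over weighted partial permutation matrices $Y$ with $\|Y\|\le1$. The mean in (b) is a diagonal matrix.

Now replace $V,V',M_l$ one at a time by their translates by $h\in\Z_L^d$, $|h|\le1$. The difference $V^h-V$ is $|h|$ times a vertex. For $M_l^h-M_l$, apply Lemma \ref{flat} with $f$ a basis vector. It follows that $r(i+h,i'+h)$, and the diagonal entries in (b), change by $\prec|h|^c+L^{-c}$.

Average over a ball whose radius is a small negative power of $\jb\sigma$. It then suffices to bound by $\varrho$ the sums of the moduli of these quantities over all translates, divided by $N$.

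\emph{Step 3: the mean in (a).} View $\Dc$ as a matrix from $(i',j')$ to $(i,j)$. Then
\[
N^{-1}\sum_hr(i+h,i'+h)=N^{-1}\tr(\mathcal Y\,\E\Dc)
\]
for a weighted partial permutation matrix $\mathcal Y$ with $\|\mathcal Y\|\le1$. Write $\E[M_1\otimes M_2]=m_1\otimes m_2+\Sigma$, where $m_l=\E M_l$ is diagonal.

By (G1), $\Sigma$ is the mean of the tame tensor $\hD M_1\cdot DM_2$. Its contribution is at most
\[
N^{-1}\|V\|_2\,\|\Sigma\|_2\,\|V'\|_{2|2}\prec L^{-c}.
\]

By the definition of a dressing, $\sum_k|m_l(k+h)-m_l(k)|^2\prec|h|^2N$, the sum being over the range relevant to the vertices. Mollifying at a scale $\rho\in[1/L,1]$ gives $m_l=m_l^\rho+m_l'$. Here $\|m_l'\|_2\prec\rho N^{1/2}$, and the derivatives of $m_l^\rho$ up to order $C$ are $\prec\rho^{-C}$. The terms containing $m_l'$ contribute
\[
\prec N^{-1}\|m_l'\|_2\,\|V\|_{1|3}\,\|V'\|_2\prec\rho.
\]

For $m_1^\rho\otimes m_2^\rho$ we return to the time integrals and fix $i,i'$. Replacing the factors $\epsilon$ by $1$ costs $\prec\alpha^2T^2/N$. The sum of the resonance functions of the two vertices depends only on the free legs. For fixed $s$, the phase is therefore
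\[
\ee\big(\lambda t-(t+\sigma-s)\Omega\big)
\]
times a factor of modulus one that depends neither on $t$ nor on the two internal lines. Since $s\leq t$, we have $t+\sigma-s\geq\sigma$. Apply Lemma \ref{disp}, with $k_1,k_2$ on the internal lines and $k_3$ on the leg $j$. Integration in $s$ gives a factor $\alpha^2T\lesssim1$. So this term is $\prec\rho^{-C}\jb\sigma^{-c}$, and a suitable choice of $\rho$ proves (a).

\emph{Step 4: the mean in (b).} By (a), $\|\Dc\cdot M_3\|_2\prec\varrho\,\|M_3\|_2\prec\varrho N^{1/2}$. The Cauchy--Schwarz inequality gives the averaged bound required in Step 2.

\emph{Step 5: proof of (c).} Let $X=\Dc(w)$, viewed as a matrix from $i$ to $(j,j')$. By (N), both $X$ and $DX$ have norm $\prec1$, with the derivative leg on either side. Fix an integer $m\ge1$, and put
\[
x_q=\tr(X^*X)^q,\qquad\psi=(X^*X)^m,\qquad Y=X\psi.
\]
Then $\|\psi\|_2^2=x_{2m}$ and $\|Y\|_2^2=x_{2m+1}$. As in \eqref{holder}, $\|D\psi\|_2^2\prec x_{2m-1}$ and $\|DY\|_2^2\prec x_{2m}$. Apply (G1) to the displayed factor $w$ in
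\[
\E x_{2m+1}=\E\langle\Dc(w)\psi,Y\rangle .
\]
There are three kinds of terms.
\begin{itemize}
\item If the derivative falls on $\psi$, part (a) gives $\varrho\,\|D\psi\|_2\|Y\|_2$.
\item If it falls on $Y$, use the order $\psi,V,V',DY$. Then $V'$ is $(2|2)$, which gives $L^{-c}\|\psi\|_2\|DY\|_2$.
\item If it falls on $M_l$, then $DM_l$ is joined to $V'$ by two lines. Together they form a $3$-tensor $B$ with two legs on $V$. We have $\|B\|_2\prec\|DM_l\|_2\|V'\|_{2|2}\prec L^{-c}N^{1/2}$. The order $DM_l,V'$ shows that $B$ has norm $\prec1$ from these two legs to $j'$. Lemma \ref{flat} gives $L^{-c}\|\psi\|_2\|Y\|_2$.
\end{itemize}
Define $y$ by $y^{4m+2}=|\Lambda|^{-1}\E x_{2m+1}$. H\"older's inequality gives $y^{4m+2}\prec\varrho\,(y^{4m}+y^{4m+1})$, so $y\prec\varrho^{1/2}$. The exponent of $R$ here does not depend on $m$. Taking $m$ large proves (c).
\end{proof}

\subsection{Integration by parts}
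Let $w,w'$ be fields. Let $\psi,\psi'$ be random vectors, or random matrices whose second legs are contracted with each other. Put $\Gamma=\hD w\cdot Dw'$. Apply (G1) to $w$. In the term where the derivative falls on $w'$, apply it again to $\Gamma$; in the others, apply it to $w'$. This expresses $\E V(w,w',\psi,\psi')$ as a sum of expectations of the following terms, and of those with $\psi,\psi'$ exchanged:
\begin{align}
&V(\E\Gamma,\psi,\psi'),\tag{E0}\label{E0}\\
&V(B,D\psi,\psi'),\qquad B=\hD\Gamma\ \text{ or }\ B=D\hD w\cdot\hD w',\tag{E1}\label{E1}\\
&V(\hD w,\hD w',D\psi,D\psi'),\tag{E2}\label{E2}\\
&V(\hD w,\hD w',D^2\psi,\psi').\tag{E3}\label{E3}
\end{align}
In \eqref{E1}, $B$ has two legs on $V$ and one on the derivative leg of $D\psi$. In \eqref{E2} and \eqref{E3}, the derivative legs of $\hD w,\hD w'$ are contracted with those of $\psi,\psi'$.

For $V=V_J^\lambda$, two of these terms are always small. Since $\E\Gamma$ is diagonal, \eqref{E0} is $\prec\alpha TN^{-1}\|\psi\|_2\|\psi'\|_2$. In \eqref{E2} the vertex is $(2|2)$ between $D\psi$ and $D\psi'$, so this term is $\prec L^{-c}\|D\psi\|_2\|D\psi'\|_2$.

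\begin{lem}\label{reg}
For $h\in\Z_L^d$ with $|h|\leq1$, we have $\E|b_{k+h}|^2-\E|b_k|^2\prec|h|^c+L^{-c}$.
\end{lem}
\begin{proof}
Let $y=b^h-b$. It suffices to bound $\E|y_k|^2$. By the Gaussian Poincar\'e inequality, it suffices to bound $\E\|(U^h-U)^*v\|^2$ for a basis vector $v$. Duhamel's formula gives
\[
U^h-U=3U\int_0^tU^{-1}\big[V(y,b+b^h)+(V^h-V)(b^h,b^h)\big]U^h\,ds.
\]
The second term has norm $\prec|h|$. After freezing, the first leads to expectations $\E V_J^\lambda(w,w',\psi,\psi')$. Here $w$ is a component of $y$, and $\psi,\psi'$ are tame matrices applied to $v$. So $\psi,\psi'$ and their derivatives have Hilbert--Schmidt norm $\prec1$.

By Lemma \ref{tame}, $\|Dw\|_2+\|D^2w\|_2\prec|h|N^{1/2}$. Now apply Lemma \ref{flat} to $V_J^\lambda(\psi')\cdot B$ in \eqref{E1}, and to $V_J^\lambda(\psi')\cdot\hD w$ in \eqref{E3}.
\end{proof}

\subsection{Vertices in the future}
\begin{prop}\label{forward}
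Let $J=[t_0,t_1]$ be a block, let $V$ be any vertex, and let
\[
\mathcal F=\E\int_JV_{t+\sigma}\big(b(t),b(t),\psi(t),\psi(t)\big)\,dt.
\]
\begin{enumerate}
\item If $\psi=N^{-1/2}b$, then $\mathcal F\prec\varrho$.
\item If $\psi=S^{\pm p/2}$, then $\mathcal F\prec\big(\varrho^\theta+L^{C\theta}\varrho\big)\,\E\tr S(t_0)^{\pm p}$.
\end{enumerate}
\end{prop}
\begin{proof}
We use \eqref{E0}--\eqref{E3} at each time $t$, and then freeze. Functions of $t$ are frozen on $J$, and functions of earlier times on $[0,T']$.

Call $\int_0^t\ee(\lambda s)V_s(w)\,ds$, with a field $w$ and a dressing on each free leg, a \emph{cubic insertion}. Call $\int_0^t\ee(\lambda s)V_s\,ds$, with a dressing on each leg, a \emph{quartic insertion}. By \eqref{DU}, both $D^2b$ and $Z=DU\,U^{-1}$ are superpositions of cubic insertions. The derivative $DZ$ consists of quartic insertions and of pairs of cubic vertices joined by one line. In such a pair, Fubini's theorem lets us regard either vertex as a cubic insertion, and freeze the other into a tame tensor.

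We have $DS=ZS+SZ^*$, and similarly for $S^{-1}$; we treat only $S$. Put $\mathcal N=1$ in case (1) and $\mathcal N=\|S(t_0)^{p/2}\|_2$ in case (2). After freezing, $\psi$ and $D\psi$ have Hilbert--Schmidt norm $\prec\mathcal N$, by \eqref{holder}. So \eqref{E0} and \eqref{E2} are $\prec L^{-c}\mathcal N^2$. In \eqref{E1}, $B$ is a cubic insertion with two legs on $V_{t+\sigma}$. This term is $\prec\varrho\,\mathcal N^2$, by Lemma \ref{double}(c).

Only \eqref{E3} remains. In case (1), $D^2\psi$ is a cubic insertion with all three legs on $V_{t+\sigma}$. Its field, divided by $N^{1/2}$, has norm $\prec1$. So Lemma \ref{double}(b) applies.

In case (2), $D^2\psi$ is a sum of strings
\[
S^{i_1}Z\,S^{i_2}Z\,S^{i_3}\qquad\text{and}\qquad S^{i_1}DZ\,S^{i_3},
\]
with possible adjoints and with exponents summing to $p/2$. We put $i_2=0$ in strings of the second kind. The left end of the string and the two derivative legs are attached to $V_{t+\sigma}$. The right end is attached to $\psi'$, the second copy of $\psi$. There are three configurations.

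\smallskip
(A) \emph{Two cubic vertices, one of which carries both derivative legs.} That vertex forms a double bond with $V_{t+\sigma}$, and neither line contains a power of $S$. The rest of the string has Hilbert--Schmidt norm $\prec\mathcal N$, by \eqref{holder}. Lemma \ref{double}(c) gives $\varrho\,\mathcal N^2$.

(B) \emph{One quartic vertex.}

(C) \emph{Two cubic vertices $Z_1,Z_2$, in this order along the string, each with one derivative leg.}
\smallskip

In (B) and (C), suppose first that $i_1+i_2\leq\theta p$. The components of $K^{-2i_1}S^{i_1}$ are dressings, with exponents of $R$ independent of $p$. This is because each undifferentiated component of $U$ on $J$ has norm $O(K)$, and powers of $\log L$ are absorbed by $R$. Put this dressing on the line from $V_{t+\sigma}$ to the first vertex of the string. Apply Lemma \ref{double}(b) in case (B), and Lemma \ref{double}(c) in case (C). The remainder of the string has Hilbert--Schmidt norm
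\[
\prec\|S(t_0)^{p/2-i_1}\|_2\lesssim K^{2i_1}\mathcal N,
\]
since $\|S^{-1}\|\lesssim K^2$. The total is $\prec K^{4\theta p}\varrho\,\mathcal N^2=L^{4d\theta}\varrho\,\mathcal N^2$.

Suppose next that $i_1+i_2>\theta p$. Replace the powers of $S$ in the string by arbitrary matrices $X_1,X_2,X_3$, omitting $X_2$ in (B). We estimate the resulting multilinear form, for fixed $g$, when one matrix has Hilbert--Schmidt norm $1$ and the others have operator norm $1$.
\begin{itemize}
\item If $X_3$ is the Hilbert--Schmidt matrix, (N) gives $\prec\mathcal N$.
\item If it is $X_1$ in case (B), Lemma \ref{double}(a) gives $\prec\varrho\,\mathcal N$. The double bond is formed by the two derivative legs.
\item If it is $X_1$ or $X_2$ in case (C), put it first, followed by $Z_1,V_{t+\sigma},Z_2,\psi'$. The remaining matrices sit on the bonds. Then $V_{t+\sigma}$ is $(2|2)$, which gives $\prec L^{-c}\mathcal N$.
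\end{itemize}
Now interpolate, by the multilinear Riesz--Thorin theorem for Schatten classes, to the exponents $p/i_1,p/i_2,p/i_3$. The components of $S^{i_l}$ have $(p/i_l)$-th Schatten norm $O(\|S(t_0)\|_p^{i_l})$. We obtain $\prec\varrho^{2(i_1+i_2)/p}\mathcal N^2\leq\varrho^\theta\mathcal N^2$. Taking expectations completes the proof.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{closing}

\subsection{Expansion over one step}
Apply Lemma \ref{contract}(1) to $V_t$. On an interval of length $\Delta$, each Duhamel iteration then gains a factor $\alpha\Delta$, within the class of fields or of tame matrices. With $b=b(t)$, we obtain
\begin{equation}\label{taylor}
\begin{aligned}
\|b(t+\Delta)-b-b^{(1)}-b^{(2)}\|&\prec\alpha^3\Delta^3N^{1/2},\\
\|U(t+\Delta)U(t)^{-1}-1-\mathcal A_1-\mathcal A_2\|&\prec\alpha^3\Delta^3.
\end{aligned}
\end{equation}
Here
\[
b^{(1)}=\int_0^\Delta V_{t+\sigma}(b,b,b)\,d\sigma,\qquad b^{(2)}=3\iint_{0<\sigma'<\sigma<\Delta}V_{t+\sigma}\big(b,b,V_{t+\sigma'}(b,b,b)\big)\,d\sigma'd\sigma,
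\]
and $\mathcal A_j$ is the derivative of $b^{(j)}$ with respect to $b$. We sum these steps using the identity
\begin{equation}\label{steps}
F(t_1)-F(t_0)=\frac1\Delta\int_{t_0}^{t_1-\Delta}\big(F(t+\Delta)-F(t)\big)\,dt+O(\Delta\sup|F'|),
\end{equation}
in which the integral is omitted if $t_1-t_0<\Delta$.

Every second order term involves a $6$-tensor $P_t$. It consists of two vertices $V_{t+\sigma}$ and $V'_{t+\sigma'}$ joined by one bond, integrated over $[0,\Delta]^2$ or over a triangle. Its entries are $\ee(-t\Omega)$ times coefficients of size $O(\alpha^2\Delta^2N^{-2})$ that do not depend on $t$, where $\Omega$ is now summed over six legs. Write $P=P^{\rm pair}+P^\circ$, where $P^{\rm pair}$ keeps the entries whose six indices form three conjugate pairs. Let $P(b^4)$ be a matrix obtained by inserting $b(t)$ in any four legs.

\begin{lem}\label{unpaired}
We have $\|P^\circ(b^4)\|_{*[0,T']}\prec\Delta^2L^{-c}$.
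\end{lem}
\begin{proof}
After freezing, we must bound $\mathsf P(w_1,\dots,w_4)$, where the $w_l$ are fields and $\mathsf P=\int_J\ee(\lambda t)P^\circ_t\,dt$. The entries of $\mathsf P$ are
\[
O\big(\Delta^2N^{-2}\min(1,|T(\Omega-\lambda)|^{-1})\big).
\]
In any splitting of the six legs, one side has at least three legs, and two of these have the same sign. By Schur's test and \eqref{count2}, all norms of $\mathsf P$ with both sides nonempty are $\prec\Delta^2L^{-c}$.

Apply (G2) four times, removing one field each time. It remains to bound the means that appear. Those with an odd number of fields vanish.

A mean with two fields contracts two legs of $\mathsf P$ with a bounded diagonal matrix. The other four indices contain no conjugate pair, since otherwise all six would be paired. So the result is $\alpha\Delta^2R^C$ times a tensor $\mathsf V$ to which Lemma \ref{vertex} applies.

The mean with four fields is a diagonal matrix. For the same reason, its entries have the form $\alpha\Delta^2N^{-1}\E\mathsf V(w_1,\dots,w_4)$. They are $\prec\alpha\Delta^2$, by Lemma \ref{contract}(1).
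\end{proof}

Consider now $P^{\rm pair}$. If a conjugate pair lies on one vertex, then all wave numbers coincide. Such entries, and entries with other coincidences, contribute $\prec\alpha^2\Delta^2/N$ to $\|P^{\rm pair}(b^4)\|$. Up to this error, the three legs of $V$ are matched with those of $V'$, and the two resonance functions are $\Omega$ and $-\Omega$. The time integral is then
\begin{equation}\label{kernel}
\Phi_\Delta(\Omega)=\int(\Delta-|s|)\,\ee(s\Omega)\,ds,\qquad|\Phi_\Delta(\Omega)|\lesssim\Delta\min(\Delta,|\Omega|^{-1}).
\end{equation}
The range of integration is $[-\Delta,\Delta]$ for the square, and one half of this for a triangle.

We use three elementary facts about the resulting sums.
\begin{itemize}
\item By (G2), $N^{-1}\sum_k\phi(k)(|b_k|^2-\E|b_k|^2)\prec N^{-1/2}$ for deterministic $|\phi|\leq1$.
\item Riemann sums of smooth functions times $\Phi_\Delta(\Omega)$ differ from the integrals by $\prec\Delta^C/L$.
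\item With one leg fixed, $\Omega$ is a nondegenerate quadratic polynomial in any two of the other wave numbers. Hence, for amplitudes $\varphi$ that are smooth and decaying in those two,
\begin{equation}\label{stat}
\Big|\int\varphi\,\ee(s\Omega)\Big|\lesssim\jb s^{-d}\big(\|\varphi\|_{L^1}+\|\widehat\varphi\|_{L^1}\big),
\end{equation}
uniformly in the fixed leg.
\end{itemize}

\subsection{The kinetic equation}
\begin{prop}\label{kinetic}
For $t\leq T'$ and all $k$, we have $\big|\E|b_k(t)|^2-n^\ell(t,k)\big|\leq L^{-c\eta}$.
\end{prop}
\begin{proof}
Let $n_L(t,k)=\E|a_k(t)|^2$. Let $\phi\geq0$ be a smooth bump of radius $\rho\in[L^{-1/2},1]$ with $N^{-1}\sum\phi=1$. Apply \eqref{taylor} and \eqref{steps} to $F=N^{-1}\sum\phi\,\E|b_k|^2$, for which $F'\prec\alpha\rho^{-d}$.

Absorb $\rho^C\phi$ into the symbol of the vertex. The first order term is then an average over $\sigma\in[0,\Delta]$ of the expressions in Proposition \ref{forward}(1), summed over at most $R^C$ blocks. It is $\prec\rho^{-C}\Delta^{-c}$. The third order remainder is smaller. So are the terms with $P^\circ$, by Lemma \ref{unpaired}, since they have the form $N^{-1}\langle b,P^\circ(b^4)b\rangle$.

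In the paired terms we replace each $|b_k|^2$ by its mean. Put $\mathsf F=\Delta^{-1}\Phi_\Delta\geq0$, with $\Phi_\Delta$ the kernel of the square. In the variables $a$, the term $|b^{(1)}|^2$ has two matchings and gives $2\alpha^2\Delta\,n_1n_2n_3\,\mathsf F(\Omega)$. The term $2\operatorname{Re}\bar b\,b^{(2)}$ gives
\[
2\alpha^2\Delta\,(-nn_2n_3+n_1nn_3-n_1n_2n)\,\mathsf F(\Omega),
\]
according as the first, second or third input has been expanded. Therefore
\[
F(t)-F(0)-2\alpha^2\int_0^tN^{-1}\sum_k\phi(k)\jb k^{2\ell}\Kc_L(n_L)(k)\,dt'\prec\rho^{-C}\Delta^{-c}.
\]
Here $\Kc_L$ is $\Kc$ with $\int dk_1dk_3$ replaced by $N^{-2}\sum$, with $\boldsymbol\delta$ replaced by $\mathsf F$, and with the squares of the four cutoffs inserted.

Let $\|f\|_{(\ell)}=\sup_k\jb k^{2\ell}|f(k)|$. We have
\[
\frac{\jb k^{2\ell}}{\jb{k_1}^{2\ell}\jb{k_2}^{2\ell}\jb{k_3}^{2\ell}}\lesssim\sum_{i<j}\jb{k_i}^{-2\ell}\jb{k_j}^{-2\ell}.
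\]
By \eqref{stat} and the positivity of $\mathsf F$, the trilinear operator $\Kc_L$ is bounded in this norm, uniformly in $L$. Since $n$ is Schwartz, \eqref{stat} also gives $\|\Kc_L(n)-\Kc(n)\|_{(\ell)}\lesssim\Delta^{-1}$.

Let $x(t)=\|n_L(t)-n(t/\Tk)\|_{(\ell)}$. Lemma \ref{reg} converts averages against $\phi$ into pointwise values, so
\[
x(t)\lesssim R^C\big(\rho^c+\rho^{-C}\Delta^{-c}\big)+\alpha^2\int_0^t(x+x^3)\,dt'.
\]
Take $\rho$ to be a small negative power of $\Delta$. Since $\kappa\ll\eta$ and $\alpha^2T\lesssim1$, Gronwall's inequality and continuity finish the proof.
\end{proof}

\subsection{The bound on the linearized flow}
The next estimate must not lose any power of $R$.

\begin{lem}\label{paired}
With high probability, $\|P_t^{\rm pair}(b^4)\|\lesssim\alpha^2\Delta$ for all $t\leq T'$.
\end{lem}
\begin{proof}
Suppose first that the two free legs are matched with each other. The matrix is then diagonal, with entries
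\[
\alpha^2N^{-2}\sum_{k_1,k_2}WW'\,\Phi_\Delta(\Omega)\,|b_{k_1}|^2|b_{k_2}|^2.
\]
By \eqref{count3} and \eqref{kernel}, $N^{-2}\sum|\Phi_\Delta(\Omega)|\prec\Delta$. So concentration and Proposition \ref{kinetic} let us replace $|b_k|^2$ by $n^\ell(t,k)$, with an error $\prec\alpha^2\Delta L^{-c\eta}$. This error is $o(\alpha^2\Delta)$, because $\kappa\ll\eta$. Pass to the integral. By \eqref{stat}, the entries are $O(\alpha^2\Delta)$.

Otherwise each free leg is matched with a factor $b$. Up to conjugations, the entries are
\[
\alpha^2\Delta N^{-1}\,b_kb_{k'}\,\Xi(k,k'),\qquad\Xi(k,k')=\frac1{\Delta N}\sum_{k_1}WW'\,\Phi_\Delta(\Omega)\,|b_{k_1}|^2.
\]
We again replace $|b_{k_1}|^2$ by $n^\ell$ and pass to the integral. By Schur's test, \eqref{count3} and $b_k\prec1$, the error is $o(\alpha^2\Delta)$ in operator norm.

As a function of $k_1$, $\Omega$ is either a nondegenerate quadratic polynomial, or linear with gradient $\pm2Q(k-k')$. So the integral in $k_1$ decays like $\jb s^{-d/2}$ or like $\jb{s|k-k'|}^{-2}$. Since $d\geq3$, the new kernel is $O(\min(\Delta,1+|k-k'|^{-1}))$. The squared Hilbert--Schmidt norm of the matrix is thus
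\[
\lesssim(\alpha^2\Delta)^2N^{-2}\sum_{k,k'}|b_k|^2|b_{k'}|^2\min\big(\Delta,1+|k-k'|^{-1}\big)^2.
\]
Replace $|b|^2$ by $n^\ell$ once more. As $|k|^{-2}$ is locally integrable, the normalized sum is $O(1)$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{key}]
Let $F(t)=\E\tr S(t)^p$ and $G=U(t+\Delta)U(t)^{-1}$. The Lieb--Thirring inequality \cite{LT} states that $\tr(X^{1/2}YX^{1/2})^p\leq\tr X^pY^p$ for positive matrices. It gives
\[
\tr S(t+\Delta)^p\leq\tr\big(S(t)^p(G^*G)^p\big).
\]
By \eqref{taylor},
\[
(G^*G)^p=1+p(\mathcal A_1+\mathcal A_1^*)+\sum P_t(b^4),
\]
up to an error $\prec\alpha^3\Delta^3$ in operator norm. The sum has $O(1)$ terms of the kind considered above.

Insert this in \eqref{steps} on a block $J=[t_0,t_1]$. On this block $F(t)\lesssim F(t_0)$ and $F'\prec\alpha F(t_0)$. Relative to $F(t_0)$, the contributions are as follows.
\begin{itemize}
\item The first order term is $\prec\Delta^{-c\theta}+L^{C\theta}\Delta^{-c}$. This is Proposition \ref{forward}(2), averaged over $\sigma\in[0,\Delta]$.
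\item The terms with $P^\circ$ are $\prec\Delta L^{-c}$, by Lemma \ref{unpaired} and freezing $S^p$ in trace norm.
\item The terms with $P^{\rm pair}$ are $O(\alpha^2|J|)$, by Lemma \ref{paired}.
\item The remainders are $\prec\alpha\Delta^2$.
\end{itemize}
By the choice of $\eta\gg\theta\gg\kappa$,
\[
F(t_1)\leq\big(1+O(\alpha^2|J|)+L^{-c\theta\eta}\big)F(t_0).
\]
The interval $[0,T']$ is a union of at most $R^C\ll L^{c\theta\eta}$ blocks. Hence $F(t)\lesssim F(0)\lesssim R^dN$. The same argument applies to $S^{-1}$, with $(G^*)^{-1}$ in place of $G$.

By Markov's inequality, with probability at least $3/4$ we have $\tr S^{\pm p}\leq R^CN$ at the endpoints of all these blocks. By Lemma \ref{stab}(1), on this event
\[
\sup_{t\leq T'}\|U(t)^{\pm1}\|\leq2(R^CN)^{1/(2p)}\leq N^{1/p}=K.
\]
The bound $\|g\|\leq N$ holds with high probability. So do (ii) and (iii) with $z=1$, by Lemma \ref{tame}. This proves \eqref{hyp} at time $T'$, for every $h$, and the induction reaches $T'=T$. The assertions of Proposition \ref{key} now follow from the construction of $\Theta$, Lemma \ref{stab}(1) and Proposition \ref{kinetic}.
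\end{proof}

\begin{thebibliography}{BGHS}
\bibitem[BDH1]{BDH1} A. Black, R. Drogin and F. Hern\'andez, \emph{Tail bounds for the Dyson series of random Schr\"odinger equations}, arXiv:2502.02566.
\bibitem[BDH2]{BDH2} A. Black, R. Drogin and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.
\bibitem[Bl]{Bl} H. F. Blichfeldt, \emph{Notes on geometry of numbers}, Bull. Amer. Math. Soc. 27 (1921).
\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
\bibitem[BGHS]{BGHS} T. Buckmaster, P. Germain, Z. Hani and J. Shatah, \emph{Onset of the wave turbulence description of the longtime behavior of the nonlinear Schr\"odinger equation}, Invent. Math. 225 (2021).
\bibitem[Ch]{Ch} S. Chatterjee, \emph{Fluctuations of eigenvalues and second order Poincar\'e inequalities}, Probab. Theory Related Fields 143 (2009).
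\bibitem[CG]{CG} C. Collot and P. Germain, \emph{Derivation of the homogeneous kinetic wave equation: longer time scales}, J. Funct. Anal. 290 (2026); arXiv:2007.03508.
\bibitem[DH1]{DH1} Y. Deng and Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).
\bibitem[DH2]{DH2} Y. Deng and Z. Hani, \emph{Propagation of chaos and higher order statistics in wave kinetic theory}, arXiv:2110.04565.
\bibitem[DH3]{DH3} Y. Deng and Z. Hani, \emph{Derivation of the wave kinetic equation: full range of scaling laws}, arXiv:2301.07063.
\bibitem[DH4]{DH4} Y. Deng and Z. Hani, \emph{Long time justification of wave turbulence theory}, arXiv:2311.10082.
\bibitem[DNY]{DNY} Y. Deng, A. Nahmod and H. Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022).
\bibitem[HT]{HT} D. Huang and J. A. Tropp, \emph{From Poincar\'e inequalities to nonlinear matrix concentration}, arXiv:2006.16561.
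\bibitem[Le]{Le} M. Ledoux, \emph{The concentration of measure phenomenon}, Amer. Math. Soc., 2001.
\bibitem[LT]{LT} E. H. Lieb and W. Thirring, \emph{Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}, in Studies in Mathematical Physics, Princeton Univ. Press, 1976.
\bibitem[LS]{LS} J. Lukkarinen and H. Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011).
\bibitem[LP]{LP} F. Lust-Piquard and G. Pisier, \emph{Non commutative Khintchine and Paley inequalities}, Ark. Mat. 29 (1991).
\bibitem[Pi]{Pi} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206, Springer, 1986.
\bibitem[Sc]{Sc} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968).
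\end{thebibliography}
\end{document}
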